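# Ordered random walks, alternating sign matrices and the Tracy–Widom distribution

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove edge universality for two families of interacting lattice paths for which no determinantal structure is known. The first encodes a uniformly random alternating sign matrix. Its top paths converge along the arctic curve to the Airy line ensemble, so the frozen boundary has GUE Tracy–Widom fluctuations. The second consists of $N$ ordered random walks, with an arbitrary log-concave step distribution of finite range and a short-range repulsion, pressed against a wall by an area tilt $\lambda$. Here the same limit holds whenever $N\to\infty$ and $\lambda\to0$. Both results follow from a general criterion. It combines the Aggarwal–Huang characterization of the Airy line ensemble with a comparison between a path ensemble and the same ensemble without its top path.

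## 1. Introduction and results

Following [BDJ], Johansson [Jo1] showed that the first rows of a Plancherel random partition, the longest weakly increasing subsequence of a random word, and the frozen boundary of the Aztec diamond fluctuate like the largest eigenvalues of a GUE matrix. These models can be written as families of non-intersecting paths. The scaling limit of the top paths in such families is the *Airy line ensemble* $\mathcal A_1>\mathcal A_2>\dots$, see [PS], [Jo2], [CH]. It is stationary and symmetric in time. The points $\mathcal A_k(0)$ form the Airy point process, and $\mathcal A_1(0)$ has the Tracy–Widom distribution $F$ of [TW].

The proofs use determinantal formulas, but the limit is expected to survive interactions that destroy them, see [St]. Edge universality is known for lozenge tilings of polygons [AH2] and for discrete $\beta$-ensembles [GuH], both of which retain a strong algebraic structure. For walks with a general step distribution it is known when the number of walks is at most a small power of their length [DFW], so that the paths are far apart. We treat two models in which the paths may be densely packed.

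An *alternating sign matrix* (ASM) of order $n$ is an $n\times n$ matrix with entries $0,\pm1$ whose nonzero entries alternate in sign and sum to $1$ in every row and column. ASMs are in bijection with families of $n$ up-right paths in $\{1,\dots,n\}^2$ that may touch at vertices but neither cross nor share edges. Path $k$ enters at $(k,1)$ from below and leaves at $(n,n+1-k)$ to the right. The nonzero entries are the turns at vertices visited by a single path, so the first path bounds a frozen corner of zeros. Let $X_k(t)$ be the second coordinate of the point of path $k$ on the line $x+y=t$.

Giving weight $2$ to each entry $-1$ produces the Aztec diamond measure [EKLP]. We consider instead the uniform measure, which is square ice with domain wall boundary conditions. In this case $X_1(t)$ is close to $n\mathfrak a(t/n)$, where

$$
\mathfrak a(\tau)=\tfrac12\Bigl(\tau-1+\sqrt{3\tau(2-\tau)}\Bigr),\qquad \tfrac12<\tau<\tfrac32. \tag{1.1}
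$$

This arctic curve was predicted in [CP1], [CS] and established by Aggarwal [Ag]. Ayyer, Chhita and Johansson [ACJ] proved that the maximal distance of the first path from the diagonal has GOE Tracy–Widom fluctuations, and conjectured convergence of the path to the Airy process. Further evidence is given in [CP2].

We interpolate paths linearly. The symbol $\Rightarrow$ denotes convergence in distribution, jointly in $k\ge1$ and uniformly for $s$ in compact sets.

**Theorem 1.1.** *Fix $\tau\in(1/2,3/2)$ and put $v=\mathfrak a'(\tau)$, $\sigma^2=v(1-v)$,*

$$
H=\Bigl(\frac{\sigma^4n}{2|\mathfrak a''(\tau)|}\Bigr)^{1/3},\qquad L=\frac{2H^2}{\sigma^2}. \tag{1.2}
$$

*For a uniformly random ASM of order $n$, as $n\to\infty$,*

$$
\frac{X_k(\tau n+Ls)-n\mathfrak a(\tau+Ls/n)}{H}\ \Rightarrow\ \mathcal A_k(s). \tag{1.3}
$$

*In particular, $\mathbb P[X_1(\lfloor\tau n\rfloor)\le n\mathfrak a(\tau)+\xi H]\to F(\xi)$ for every $\xi\in\mathbb R$.*

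The proof is in Section 5.

Our second result needs no exact formula. A *local rule* consists of the following data.

- A log-concave probability distribution $p$ on $\mathbb Z$ whose support is a finite interval with at least two points. Its mean is $v$ and its variance is $\sigma^2$.
- Nondecreasing log-concave functions $w_{-1},w_0,w_1:\mathbb Z\to[0,1]$ that equal $1$ on $[R,\infty)$ for some $R\ge0$, with $w_0(x)=0$ for $x<0$.

Given $\lambda\ge0$, the weight of $N$ integer-valued paths on a finite time interval is

$$
\pi(X)=\prod_{k,t}p\bigl(X_k(t+1)-X_k(t)\bigr)e^{-\lambda X_k(t)}\prod_{k<N}W(X_k,X_{k+1}),
\qquad W(x,y)=\prod_{t}\prod_{r=-1}^{1}w_r\bigl(x(t)-y(t+r)\bigr). \tag{1.4}
$$

Only factors whose times lie in the interval are included. The choice $w_0=\mathbf 1_{[1,\infty)}$, $w_{\pm1}=1$ gives strictly ordered walks. These are not covered by the Karlin–McGregor formula once the walks can jump over each other.

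Let $v=0$ and $\lambda>0$, and impose the wall $X_N\ge0$. Letting the time interval increase to $\mathbb Z$, with the lowest possible boundary values, gives a stationary law $\mathbb P^{N,\lambda}$, constructed in Section 4.

**Theorem 1.2.** *Fix a local rule with $v=0$, and put $H=(\sigma^2/2\lambda)^{1/3}$, $L=2H^2/\sigma^2$. Let $N\to\infty$ and $\lambda\to0$ along any sequence. There are constants $m=m(N,\lambda)$ such that, under $\mathbb P^{N,\lambda}$,*

$$
\frac{X_k(Ls)-m}{H}\ \Rightarrow\ \mathcal A_k(s).
$$

The theorem is proved in Section 4. No relation between $N$ and $\lambda$ is required.

For nearest-neighbour walks in continuous time, the analogous model is a gas of free fermions in a linear potential. With infinitely many paths, its one-time correlations are given by the discrete Bessel kernel of [Jo1]. Theorem 1.2 is thus a universality statement for the Plancherel edge limit proved there.

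For fixed $N$, the limit $\lambda\to0$ of ordered walks was found in [IVW]. The subsequent limit $N\to\infty$ of the resulting determinantal diffusions was taken in [FS], [DS].

We now state the criterion behind both theorems. Fix a local rule and $\kappa\ge0$. For each $n$, let $X$ be a random family of $N_n\to\infty$ paths. Let $H=H_n\to\infty$, $L=2H^2/\sigma^2$ and $\lambda=\kappa/(LH)$. For integers $t_n$ and reals $m_n$, put

$$
Y_k(s)=\frac{X_k(t_n+Ls)-m_n-vLs}{H}-\kappa s^2. \tag{1.5}
$$

We make three assumptions.

**(G)** Fix $k$ and $S$. For large $n$ and all integer intervals $[a,b]\subset[t_n-SL,t_n+SL]$, the conditional law of $X_1,\dots,X_k$ on $(a,b)$, given all other variables, is proportional to (1.4).

**(B)** For each $k$, all large $n$ and all $x,y$,

$$
\mathbb P[X_1(t_n)=y,\ X_{k+1}(t_n)\ge x]\le\mathbb P[X_1(t_n)=y]\,\mathbb P[X_k(t_n)\ge x].
$$

**(P)** For each $\varepsilon>0$ there is an $h$ such that, for every $s\in\mathbb R$,

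$$
\limsup_n\mathbb P\Bigl[\max_{s\le u\le s+1}(Y_1(u)+u^2)>h\Bigr]\le\varepsilon,\qquad
\limsup_n\mathbb P\Bigl[\max_{s\le u\le s+h}(Y_1(u)+u^2)<-h\Bigr]\le\varepsilon .
$$

**Theorem 1.3.** *Under* (G), (B) *and* (P) *there is a bounded deterministic sequence $c_n$ such that $Y_k(s)+s^2-c_n\Rightarrow\mathcal A_k(s)$.*

We prove this in Section 3. Conditions (G) and (B) hold for ordered walks with arbitrary fixed endpoints. For such walks the problem is therefore reduced to the order-of-magnitude estimate (P). We verify (P) only for the two models above.

The main external input is the following. Random continuous curves $Y_1>Y_2>\dots$ on $\mathbb R$ have the *Brownian Gibbs property* if, for all $k$ and $a<b$, given everything else, $Y_1,\dots,Y_k$ on $(a,b)$ are independent Brownian bridges of variance $2$ per unit time, conditioned to avoid each other and $Y_{k+1}$.

**Theorem** (Aggarwal and Huang [AH1], rescaled by $\sqrt2$). *Let $Y$ have the Brownian Gibbs property. Suppose that for every $\varepsilon>0$ there is a $K$ with*

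$$
\mathbb P\bigl[|Y_1(s)+s^2|\le\varepsilon s^2+K\bigr]\ge1-\varepsilon\quad\text{for all } s.
$$

*Then $Y_k(s)=\mathcal A_k(s)-s^2+\mathfrak l s+\mathfrak c$, where $\mathcal A$ is an Airy line ensemble independent of the random pair $(\mathfrak l,\mathfrak c)$.*

This leaves two tasks: to locate the top path on the correct scale, and to exclude the random shift. Both use the comparison in Lemma 2.2. It is a van den Berg–Kesten type inequality of the kind used by Ganguly and Hegde [GaH] for upper tails; its use for these two purposes appears to be new. The compactness argument in Section 3 follows the scheme of Corwin and Hammond [CH], see also [Se]. In Section 5 we move the starting point of the first path. This is the tangent method of Colomo and Sportiello [CS], which Aggarwal [Ag] made rigorous on the macroscopic scale.

## 2. Monotonicity

An *ensemble* is a probability measure proportional to $\pi(X)$ on the set $f_k\le X_k\le g_k$, $1\le k\le N$. The *barriers* $f_k,g_k$ are required to agree at the two ends of the time interval. They are *ordered* if they are nonincreasing in $k$. We order configurations pointwise and write $\succeq$ for stochastic domination. Note that $W(x,y)$ is increasing in $x$ and decreasing in $y$.

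**Lemma 2.1.** *Let $\pi'$ be the weight* (1.4)*, possibly multiplied by $W(X_N,y)$ for a fixed path $y$. Let*

$$
\mu\propto\pi'\,U\,\mathbf 1_{\{f\le X\le g\}},\qquad \nu\propto\pi'\,V\,\mathbf 1_{\{f'\le X\le g'\}}
$$

*be probability measures, with $U\ge0$ increasing, $V\ge0$ decreasing, $f\ge f'$ and $g\ge g'$. Then $\mu\succeq\nu$. In particular, decreasing events are positively correlated in every ensemble.*

*Proof.* Each factor of $\pi'$ is either a function of one variable or a log-concave function of a difference of two variables. Hence $\pi'(X\vee X')\pi'(X\wedge X')\ge\pi'(X)\pi'(X')$, and so

$$
\mu(X\vee X')\nu(X\wedge X')\ge\mu(X)\nu(X').
$$

For an increasing event $A$, the four functions theorem [AD] gives $\mu(A^c)\nu(A)\le\mu(A)\nu(A^c)$. Thus $\nu(A)\le\mu(A)$. For the last assertion, take $U=1$ and let $V$ be an indicator. ∎

**Lemma 2.2.** *In an ensemble with ordered barriers, the conditional law of $(X_2,\dots,X_N)$ given $X_1$ is dominated by the unconditional law of $(X_1,\dots,X_{N-1})$. In particular,* (B) *holds.*

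*Proof.* Let $\hat\pi$ be the weight (1.4) for $N-1$ paths. The first law has weight $\hat\pi$ times the decreasing function $W(X_1,\cdot)$ of its top path, with barriers $f_{k+1},g_{k+1}$. The second has weight $\hat\pi$ times an increasing function of its bottom path, obtained by summing over $X_N$, with barriers $f_k,g_k$. Apply Lemma 2.1. ∎

A *free bridge* is a single path with fixed endpoints and weight (1.4). For $\lambda=0$, its increments are bounded and exchangeable. The maximal inequality for sampling without replacement [Sf] then shows that, over its first or last $u$ steps,

$$
\mathbb P[\text{the bridge deviates from its chord by at least } y]\le Ce^{-cy^2/u}. \tag{2.1}
$$

## 3. The convergence criterion

In this section we use the coordinates (1.5). Rounding times and heights to lattice values causes errors that tend to zero, and we omit it. Let $\mathcal F_k(a,b)$ be generated by the paths of index larger than $k$ and by the first $k$ paths outside $(a,b)$.

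**3.1.** *Comparison with free bridges.* A free bridge converges in these coordinates to a Brownian bridge of variance $2$ per unit time, uniformly when its endpoints are bounded and its length is bounded below. For $\lambda=0$ this is the invariance principle of [Li]. In general the tilt contributes a density proportional to $\exp(-\kappa\int Y+o(1))$, which is uniformly integrable by (2.1). By the Cameron–Martin formula it adds $\kappa s^2$ to the mean, up to an affine function, and this term is subtracted in (1.5).

The law of $k$ interacting paths with fixed endpoints is that of $k$ independent free bridges, weighted by a function with values in $[0,1]$. We call the mean of this function the *acceptance probability*. For large $n$ the function equals $1$ on paths that are ordered at a fixed positive rescaled distance.

**Lemma 3.1.** *Let $\eta>0$, let $a,b,x,y$ range over a bounded set with $b-a\ge1$, and let $n$ be large. On the event $\{Y_k(a)\ge x,\ Y_k(b)\ge y\}$, every decreasing set $D$ of paths on $[a,b]$ satisfies*

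$$
\mathbb P[Y_k\in D\mid\mathcal F_k(a,b)]\le C\,\mathbb P[\Gamma\in D].
$$

*Here $\Gamma$ is the free bridge from $(a,x-\eta)$ to $(b,y-\eta)$. The constant $C$ depends only on $k$, $\eta$ and an upper bound for $b-a$.*

*Proof.* For $j\le k$, lower the endpoints of path $j$ to $x-j\eta/k$ and $y-j\eta/k$, and remove the factor $W(X_k,X_{k+1})$. By (G) and Lemma 2.1 this increases the probability of $D$. The new chords are parallel and at distance $\eta/k$, so the acceptance probability is at least $1/C$. ∎

The lemma also applies to random lattice intervals $[\alpha,\beta]$ such that $\{\alpha=a,\beta=b\}\in\mathcal F_k(a,b)$, by summing over $a$ and $b$.

**3.2.** *Compactness.*

**Lemma 3.2.** *We have*

$$
\lim_{x\to\infty}\ \sup_s\ \limsup_n\ \mathbb P\bigl[|Y_1(s)+s^2|>x\bigr]=0. \tag{3.1}
$$

*Moreover, $\max_{[-S,S]}|Y_k|$ is tight for all $k$ and $S$.*

*Proof.* The upper bounds follow from (P) and the ordering of the paths.

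For the lower bound in (3.1), take $h$ from (P). Let $\alpha$ be the first time in $[s-h-1,s-1]$, and $\beta$ the last time in $[s+1,s+h+1]$, at which $Y_1(u)+u^2\ge-h$. Both exist with probability at least $1-2\varepsilon-o(1)$. The chord from $(\alpha,-\alpha^2-h)$ to $(\beta,-\beta^2-h)$ is at least $-s^2-h-(h+1)^2$ at time $s$. Lemma 3.1 now gives a lower bound that is uniform in $s$. Applied on $[-S-1,S+1]$, it also bounds $\min_{[-S,S]}Y_1$ from below.

Next let $k\ge1$ and $\varepsilon>0$. We claim that for a sufficiently large $\ell$, and for every interval $I=[u-\ell,u+\ell]$, there is an $M$ with

$$
\limsup_n\mathbb P\bigl[\max_IY_{k+1}\le-M\bigr]\le4\varepsilon. \tag{3.2}
$$

By (3.1) there is an $x$, independent of $u$ and $\ell$, such that the bounds

$$
Y_1(u\pm\ell)\le-(u\pm\ell)^2+x,\qquad Y_1(u)\ge-u^2-x
$$

hold together with probability at least $1-3\varepsilon-o(1)$.

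Condition on $\mathcal F_k(u-\ell,u+\ell)$, and suppose that the two endpoint bounds hold and that $Y_{k+1}\le-M$ on $I$. Raise the endpoints of path $j\le k$ to $-(u\pm\ell)^2+x+(k+1-j)\sqrt\ell$, and require $Y_k\ge-M+1$ on $I$. This raises the paths by Lemma 2.1, and makes the interaction with $Y_{k+1}$ equal to $1$.

If $M$ is large enough, Brownian scaling bounds the acceptance probability, including the new constraint, below by a constant depending only on $k$. The chord of the first path has height $-u^2-\ell^2+x+k\sqrt\ell$ at time $u$, and the free bridge has variance $\ell+o(1)$ there. So for large $\ell$ the conditional probability that $Y_1(u)\ge-u^2-x$ is less than $\varepsilon$. This proves (3.2).

Apply (3.2) to one interval on each side of $[-S-1,S+1]$. Then use Lemma 3.1 for path $k+1$, between the first and the last time in these intervals at which it exceeds $-M$. This bounds $\min_{[-S,S]}Y_{k+1}$ from below. ∎

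**Lemma 3.3.** *The curves $(Y_k)_{k\ge1}$ are tight for locally uniform convergence, and every subsequential limit has the Brownian Gibbs property.*

*Proof.* Fix $k,S$ and $\varepsilon>0$. By Lemma 3.2 we may restrict attention to the event that $|Y_k|\le M$ on $[-S-2,S+2]$.

Let $I\subset[-S,S]$ have length $\delta<1$, and suppose that $Y_k(s')<Y_k(s)-4\varepsilon$ for some $s<s'$ in $I$. Then there is an $x\in\varepsilon\mathbb Z$, $|x|\le M+\varepsilon$, with the following property. If $\alpha$ is the first time in $I$ at which $Y_k\ge x$, then $Y_k$ goes below $x-3\varepsilon$ during $[\alpha,\alpha+\delta]$. Lemma 3.1 on $[\alpha,S+2]$, with $\eta=\varepsilon$ and $y=-M$, bounds the upper limit of this probability by $Ce^{-c/\delta}$. The case $s>s'$ is symmetric. Summing over $x$ and over $O(1/\delta)$ intervals gives equicontinuity, and hence tightness.

Next fix $s$, condition on $\mathcal F_k(s-1,s+1)$, and suppose that $Y_k(s\pm1)\ge-M$ and $z:=Y_{k+1}(s)\le M$. In the proof of Lemma 3.1 we may keep the single constraint $Y_k(s)\ge z$. The acceptance probability stays bounded below in terms of $k$ and $M$. Therefore

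$$
\mathbb P[Y_k(s)\le z+\delta\mid\mathcal F_k(s-1,s+1)]\le C\,\mathbb P[z\le\Gamma(s)\le z+\delta]\le C'\delta+o(1).
$$

So in any subsequential limit the curves are almost surely distinct at each fixed time.

Realize the convergence of a subsequence almost surely, and fix $k$ and $a<b$. The limiting endpoints of the first $k$ curves are strictly ordered and lie above $Y_{k+1}$. For Brownian bridges with these endpoints, avoiding each other and $Y_{k+1}$ has positive probability, and touching without crossing has probability zero, see [CH]. The interaction weight is eventually $1$ in the avoiding case and $0$ in the crossing case. Hence the conditional laws in (G) converge to those of avoiding Brownian bridges, and the limit has the Brownian Gibbs property. ∎

**3.3.** *Proof of Theorem 1.3.* Let $Y$ be a subsequential limit. By (3.1), Lemma 3.3 and the theorem of Aggarwal and Huang,

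$$
Y_k(s)=\mathcal A_k(s)-s^2+\mathfrak ls+\mathfrak c .
$$

The variables $Y_1(s)+s^2$ are tight uniformly in $s$, so $\mathfrak l=0$. We show that $\mathfrak c$ is deterministic.

Let $\phi\ge0$ and $\psi$ be bounded and uniformly continuous, with $\psi$ nondecreasing. Condition (B) passes to the limit and gives, for any constant $a_k$,

$$
\mathbb E\bigl[\phi(Y_1(0))\,\psi(Y_{k+1}(0)-a_k)\bigr]\le\mathbb E\bigl[\phi(Y_1(0))\bigr]\,\mathbb E\bigl[\psi(Y_k(0)-a_k)\bigr]. \tag{3.3}
$$

The number of Airy points in $(-x,\infty)$ has mean $\frac2{3\pi}x^{3/2}+O(1)$ and variance $O(\log x)$ as $x\to\infty$, see [So]. Take $a_k=-(3\pi k/2)^{2/3}$. By Chebyshev's inequality, both $\mathcal A_k(0)-a_k$ and $\mathcal A_{k+1}(0)-a_k$ tend to $0$ in probability. Letting $k\to\infty$ in (3.3), we get

$$
\mathbb E[\phi(Y_1(0))\psi(\mathfrak c)]\le\mathbb E[\phi(Y_1(0))]\,\mathbb E[\psi(\mathfrak c)].
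$$

Replacing $\phi$ by $\|\phi\|_\infty-\phi$ gives equality. Thus $\mathfrak c$ is independent of $\mathcal A_1(0)+\mathfrak c$, as well as of $\mathcal A_1(0)$. It follows that

$$
\mathbb Ee^{iu\mathcal A_1(0)}=\mathbb Ee^{iu(\mathcal A_1(0)+\mathfrak c)}\,\mathbb Ee^{-iu\mathfrak c}=\mathbb Ee^{iu\mathcal A_1(0)}\,\bigl|\mathbb Ee^{iu\mathfrak c}\bigr|^2 .
$$

Hence $|\mathbb Ee^{iu\mathfrak c}|=1$ for small $u$, and $\mathfrak c$ is constant.

Finally, let $c_n$ be a median of $Y_1(0)$ minus the median of $F$. This sequence is bounded, and it tends to $\mathfrak c$ along the chosen subsequence. All subsequential limits of $Y_k(s)+s^2-c_n$ therefore equal $\mathcal A$. ∎

## 4. Ordered walks above a wall

**4.1.** *The stationary measure.* Since $v=0$, we have $p(0)>0$. Call a nonnegative configuration on the time axis $\mathbb Z$ *admissible* if all factors in (1.4) are positive. Constant paths with a large spacing are admissible, and admissibility is preserved by pointwise minima. So there is a least admissible configuration $\underline X$, and it does not depend on time.

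For an interval $I$, consider the ensemble on $I$ with $X\ge0$ and with $X=\underline X$ at the endpoints. Extended by $\underline X$, its configurations are admissible and hence lie above $\underline X$. By Lemma 2.1 these measures increase with $I$.

Write $\mathbb P_T$ for the measure on $[-T,T]$ and $Z_T(\lambda)$ for its partition function. We have $Z_T(0)\le1$ and $Z_T(\lambda)\ge\pi(\underline X)\ge e^{-CT}$, with $C$ depending on $N$ and $\lambda$. Jensen's inequality gives

$$
\lambda\sum_t\mathbb E_TX_1(t)\le CT .
$$

Since $\mathbb E_{2T}X_1(t)\ge\mathbb E_TX_1(0)$ for $|t|\le T$, the means $\mathbb E_TX_1(0)$ are bounded in $T$.

The increasing limit $\mathbb P=\mathbb P^{N,\lambda}$ therefore exists and is stationary. It inherits (G), (B) and the positive correlation of decreasing events. The wall does not enter (G), since for $k<N$ it is implied by $X_k\ge X_{k+1}$.

**4.2.** *The height of the first path.* Note that $\lambda LH=1$. Put $K=\lceil L\rceil+1$, $C_i=[iK,(i+1)K]$ and $M=\max_{C_0}X_1$.

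**Proposition 4.1.** *Let $0<\varepsilon<1/2$, and let $q$ be the least integer with $\mathbb P[M\le q]\ge\varepsilon$. There is an $h=h(\varepsilon)$ such that*

$$
\mathbb P[M\ge q+hH]\le\varepsilon
$$

*for all $N\ge2$ and all sufficiently small $\lambda$.*

*Proof.* It suffices to prove the bound under $\mathbb P_T$, where $T\ge2K$ is a multiple of $K$.

By stationarity and positive correlation, $X_1\le q$ on any $\ell+1$ given cells with $\mathbb P$-probability at least $\varepsilon^{\ell+1}$. The same is true under $\mathbb P_T\preceq\mathbb P$. By Lemma 2.2, any event $E$ determined by $X_1$ then satisfies

$$
\mathbb P_T[E]\le\varepsilon^{-\ell-1}\,\mathbb P_T\bigl[E\cap\{X_2\le q\text{ on }C_i\cup\dots\cup C_j\}\bigr],\qquad \ell=j-i. \tag{4.1}
$$

Let $q_1=q+\lceil h_0H\rceil$, where $h_0\ge3$ is chosen below. Let $i<0$ be the largest and $j>0$ the smallest index of a cell containing a time at which $X_1\le q_1$. These exist because $X_1(\pm T)=\underline X_1\le q$. Let $E_{ij}$ be the event that these indices take given values and that $M\ge q+hH$.

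Let $\alpha$ be the first time in $C_i$, and $\beta$ the last time in $C_j$, with $X_1\le q_1$. Then $(\ell-1)K\le\beta-\alpha\le(\ell+1)K$. Condition on $\alpha,\beta$, on the lower paths, and on $X_1$ outside $(\alpha,\beta)$. Suppose that $X_2\le q$ on $[\alpha,\beta]$. By Lemma 2.1, the first path is dominated by the tilted free bridge from $(\alpha,q_1)$ to $(\beta,q_1)$, conditioned to stay at or above $q+R$.

On $E_{ij}$ the path exceeds $q_1$ on $\ell-2$ whole cells and reaches $q+hH$. This is an increasing event. Let $Q$ be the law of the untilted bridge with the same endpoints. The conditional probability of $E_{ij}$ is at most

$$
\frac{e^{-h_0(\ell-2)}\,Q[\max X\ge q+hH]}{\mathbb E_Q\bigl[e^{-\lambda\sum_t(X(t)-q)};\ X\ge q+R\bigr]}. \tag{4.2}
$$

To bound the denominator, consider bridges that stay in $[q+H,\,q+(h_0+2)H]$, and that stay below $q+3H$ except during their first and last $K/4$ steps. For small $\lambda$ these have $Q$-probability at least $c(h_0)e^{-C\ell}$, with $C$ independent of $h_0$. Indeed, by the invariance principle the descent has probability at least $c(h_0)$, and each later stretch of at most $K$ steps costs a fixed factor. By the local limit theorem and [Li], the final ascent to the point $q_1$ has probability at least $c(h_0)/H$. The normalization of the bridge is at most $C/H$.

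On these bridges $\lambda\sum(X-q)\le4\ell+C(h_0)$. So the denominator is at least $c(h_0)e^{-C_1\ell}$, with $C_1$ independent of $h_0$.

There are at most $\ell$ pairs $(i,j)$ with $j-i=\ell$. Combining (4.1), (4.2) and (2.1), we obtain for $h>h_0+1$

$$
\mathbb P_T[M\ge q+hH]\le C(h_0)\sum_{\ell\ge2}\ell\,\varepsilon^{-\ell-1}e^{-(h_0-C_1)\ell}\,e^{-c(h-h_0-1)^2/\ell}.
$$

Choose $h_0>C_1+\log(1/\varepsilon)+1$. The right-hand side then tends to zero as $h\to\infty$. ∎

*Proof of Theorem 1.2.* Let $m_n$ be a median of $M$, and take $t_n=0$, $\kappa=1$ in (1.5). Then $Y_k(s)+s^2=(X_k(Ls)-m_n)/H$.

By Proposition 4.1, both $M$ and $m_n$ lie in $[q,q+hH]$ with probability at least $1-2\varepsilon$. Hence $(M-m_n)/H$ is tight, and stationarity gives (P). Theorem 1.3 applies, and we set $m=m_n+c_nH$. ∎

## 5. Alternating sign matrices

**5.1.** *The path ensemble and its boundary.* Extend each path downwards before its entrance, and to the right after its exit, so that it is defined for $0\le t\le2n+1$. The steps of $X_k$ are $0$ or $1$. The paths neither cross nor share edges exactly when

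$$
X_k(t)-X_{k+1}(t-1)\ge1,\qquad X_k(t)-X_{k+1}(t+1)\ge0. \tag{5.1}
$$

These inequalities imply $X_k\ge X_{k+1}$. The entrance and exit conditions are given by the barriers

$$
g_k(t)=\min(t-k,\,n+1-k),\qquad f_k(t)=\max\bigl(\min(t-k,1),\ \min(t-n,\,n+1-k)\bigr).
$$

Thus the uniform measure $\mathbb P$ is an ensemble with ordered barriers, with $\lambda=0$ and $p$ Bernoulli with mean $v$. Condition (B) follows from Lemma 2.2. Inside the square the barriers confine path $k$ to a rectangle, and an up-right path between two points of a rectangle stays in it. So (G) holds near $t_n=\lfloor\tau n\rfloor$.

The first path leaves the first column at some height $r$, which is the position of the $1$ in that column. Let $Z(r)$ be the number of such ASMs and $\mathbb P_r$ the conditional measure. Conditioning on $r$ changes the barriers monotonically, so $\mathbb P_r$ increases with $r$.

By Zeilberger's theorem [Ze], $Z(r)$ is proportional to $\binom{n+r-2}{n-1}\binom{2n-r-1}{n-1}$. Hence

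$$
v_j:=\frac{Z(j+1)}{Z(j)}=\frac{(n+j-1)(n-j)}{j(2n-j-1)}. \tag{5.2}
$$

This is the only enumerative fact about ASMs that we use.

For $1/2<\rho<1$, put

$$
\theta(\rho)=\frac{3\rho^2}{2(\rho^2-\rho+1)}.
$$

This is an increasing diffeomorphism onto $(1/2,3/2)$ with $\theta(\rho)>\rho$. Substitution in (1.1) shows that, at $\theta=\theta(\rho)$,

$$
\mathfrak a'(\theta)=\frac{1-\rho^2}{\rho(2-\rho)},\qquad \mathfrak a(\theta)=\rho+\mathfrak a'(\theta)(\theta-\rho). \tag{5.3}
$$

So the line $\ell_j(t)=j+v_j(t-2-j)$ is within $O(1)$ of the tangent to $n\mathfrak a(t/n)$ at the time $n\theta(j/n)$.

Let $\rho_0=\theta^{-1}(\tau)$, and fix a compact interval $J\subset(1/2,3/2)$ containing $[\rho_0,\tau]$ in its interior. Constants below may depend on $J$ and $\tau$. For $t/n\in J$, and $j/n$ in a fixed compact subset of $(1/2,1)$, strict concavity gives

$$
c\,\frac{(t-n\theta(j/n))^2}n-C\le\ell_j(t)-n\mathfrak a(t/n)\le C\,\frac{(t-n\theta(j/n))^2}n+C. \tag{5.4}
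$$

Write $r(t)=\lfloor n\theta^{-1}(t/n)\rfloor$. By (5.2), $v_j$ is bounded away from $1$ once $j/n$ exceeds $1/2$ by a fixed amount. So for $t/n$ in a small neighbourhood of $J$, the first path turns above height $r(t)$ with probability at most $Ce^{-cn}$. By monotonicity in $r$, every increasing event $E$ satisfies

$$
\mathbb P[E]\le\mathbb P_{r(t)}[E]+Ce^{-cn}. \tag{5.5}
$$

**5.2.** *Moving the starting point.* We now describe points of the square by time and height, $z=(t,y)$. Let $1\le r<r'\le n$, and consider points with $t-y\ge2$ and $y\ge r'$. Under $\mathbb P_r$ the first path passes through $(r+2,r)$. The number of up-right paths from that point to $z$ is $K_r(z)=\binom{t-2-r}{y-r}$. Define

$$
\Lambda_{r,r'}(z)=\frac{K_{r'}(z)}{K_r(z)}\,\frac{Z(r)}{Z(r')}
=\prod_{j=r}^{r'-1}\Bigl(1+\frac{y-\ell_j(t)}{v_j(t-2-j)}\Bigr). \tag{5.6}
$$

The second equality follows from $K_{j+1}(z)/K_j(z)=(y-j)/(t-2-j)$.

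**Lemma 5.1.** (i) *For any set $\mathcal U$ of such points,*

$$
\mathbb P_r[X_1\text{ meets }\mathcal U]\le\Bigl(\min_{\mathcal U}\Lambda_{r,r'}\Bigr)^{-1}.
$$

(ii) *Let $z=(t,y)$ be such a point. Let $\Gamma$ be a uniform up-right path from $(r+2,r)$ to $z$, independent of a configuration $X$ with law $\mathbb P$. Then*

$$
\mathbb P\bigl[\Gamma>X_1\text{ on }[r+2,t]\bigr]\ \mathbb P_{r'}[X_1(t)\le y]\le\Lambda_{r,r'}(z).
$$

*Proof.* Fix the paths $X_2,\dots,X_n$. By (5.1), they constrain the first path only through the floor

$$
X_1(t)\ge\max\bigl(X_2(t-1)+1,\ X_2(t+1)\bigr).
$$

This floor is at most $X_2(t)+1$, and it is automatically respected in the first column. Let $\zeta_r(z)$ count the paths from $(r+2,r)$ to $z$ that respect it.

(i) A uniform path to $z$ from the higher starting point dominates one from the lower starting point. Hence $\zeta_{r'}(z)/K_{r'}(z)\ge\zeta_r(z)/K_r(z)$.

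Decompose configurations according to the lower paths, the last point $z$ of the first path in $\mathcal U$, and its continuation after $z$. Replacing the part before $z$ does not change these data. Summing the inequality over them gives

$$
Z(r')\ge Z(r)\,\mathbb P_r[X_1\text{ meets }\mathcal U]\,\min_{\mathcal U}\frac{K_{r'}}{K_r},
$$

which is (i).

(ii) Let $z'=(t,y')$ with $y'\le y$. A path from $(r+2,r)$ to $z$ must meet a path from $(r'+2,r')$ to $z'$. Exchanging their tails at the first meeting point is injective and respects the floor. Therefore

$$
\zeta_r(z)\zeta_{r'}(z')\le\zeta_r(z')\zeta_{r'}(z)\le\zeta_r(z')K_{r'}(z).
$$

Multiply by the number of continuations from $z'$, and sum over $z'$ and the lower paths. This yields

$$
\Lambda_{r,r'}(z)\ge\mathbb E_{r'}\Bigl[\frac{\zeta_r(z)}{K_r(z)};\ X_1(t)\le y\Bigr].
$$

The ratio inside the expectation is at least the probability, over $\Gamma$, that $\Gamma>X_2$ on $[r+2,t]$. This is a decreasing function of $X_2$. The measure $\mathbb P_{r'}$ is obtained by conditioning on an event determined by $X_1$. So by Lemma 2.2, the conditional expectation of this function given $X_1$ is at least $\mathbb P[\Gamma>X_1\text{ on }[r+2,t]]$. ∎

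**5.3.** *The position of the first path.* Put

$$
D(t)=\frac{X_1(t)-n\mathfrak a(t/n)}H .
$$

**Lemma 5.2.** *For $t_0\in nJ$ and $h\ge0$, the event $\{\max_{|t-t_0|\le L}D(t)\ge h\}$ has probability at most $Ce^{-ch}$, under both $\mathbb P_{r(t_0)}$ and $\mathbb P$.*

*Proof.* We may assume that $h\le Cn^{2/3}$, since otherwise the event is empty. Take $r=r(t_0)$ and $r'=r+\lceil n^{2/3}\rceil$.

By (5.4), $\ell_j(t)\le n\mathfrak a(t/n)+CH$ for $r\le j<r'$ and $|t-t_0|\le L$. At a point with $y\ge n\mathfrak a(t/n)+hH$, and for $h\ge C$, each factor in (5.6) is therefore at least $1+c(h-C)n^{-2/3}$. Now use Lemma 5.1(i) and (5.5). ∎

From now on let $t_0=\tau n+O(n^{2/3})$ be an integer, and write $r_a=r(t_0+aL)$. Let $z$ have time $t_0$ and height $n\mathfrak a(t_0/n)+yH+O(1)$. For fixed $y$ and $a<b$ we claim that

$$
\log\Lambda_{r_a,r_b}(z)\longrightarrow\int_a^b(y-u^2)\,du. \tag{5.7}
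$$

By (1.2), $|\mathfrak a''(\tau)|L^2/2n=H$. So for $j=r_u$ we have $\ell_j(t_0)=n\mathfrak a(t_0/n)+(u^2+o(1))H$, and the corresponding factor in (5.6) is

$$
1+\frac{(y-u^2+o(1))H}{vn(\tau-\rho_0)} .
$$

There are asymptotically $L/\theta'(\rho_0)$ values of $j$ per unit of $u$. Differentiating the second identity in (5.3) gives

$$
\theta'(\rho_0)(\tau-\rho_0)|\mathfrak a''(\tau)|=1-v .
$$

Since $HL|\mathfrak a''(\tau)|=nv(1-v)$, the constants multiply to $1$, and (5.7) follows.

By Lemma 5.2 we can fix $x\ge0$ such that $\mathbb P_{r_0}[D(t_0)\le x]\ge1/2$ for all large $n$. Let $z$ be the point at time $t_0$ and height $\lfloor n\mathfrak a(t_0/n)+xH\rfloor$. For $a\ge1$, let $\Gamma$ be an independent uniform path from $(r_{-a}+2,r_{-a})$ to $z$. Lemma 5.1(ii) and (5.7) give

$$
\limsup_n\mathbb P\bigl[\Gamma>X_1\text{ on }[r_{-a}+2,t_0]\bigr]\le2e^{ax-a^3/3}. \tag{5.8}
$$

We describe $\Gamma$ backwards in time and relative to the arctic curve:

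$$
\bar\Gamma(s)=\frac{\Gamma(t_0-Ls)-n\mathfrak a((t_0-Ls)/n)}H,\qquad s\ge0 .
$$

The chord of $\Gamma$ starts on $\ell_{r_{-a}}$ and ends at distance $O(H)$ from it. The invariance principle therefore gives

$$
\bar\Gamma(s)\ \Rightarrow\ x+B(s)-2as+s^2, \tag{5.9}
$$

where $B$ is a Brownian motion of variance $2$ per unit time.

For large $n$ the chord lies above $\ell_{r_{-a}}-(a^2+1)H$. Combine this with (5.4), and with (2.1) applied to the last $2^iL$ steps, $i\ge0$. For $A\ge1$ and large $n$, we find that with probability at least $1-Ce^{-cA}$,

$$
\bar\Gamma(s)\ge c_0s^2-C_0a^2-A(1+s)\quad\text{for all $s$ in its domain}. \tag{5.10}
$$

The constants do not depend on $a$ or $A$. The times in question lie in $nJ$.

**Lemma 5.3.** *There are constants $C_1,C_2$ such that*

$$
\lim_{a\to\infty}\ \limsup_n\ \mathbb P\Bigl[\max_{0\le s\le C_1a}D(t_0-Ls)<-C_2a^2\Bigr]=0,
$$

*uniformly over the sequences $t_0=\tau n+O(n^{2/3})$.*

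*Proof.* Fix $A$ so that (5.10) has probability at least $1/2$, and call its right-hand side $b(s)$. By (5.8) and independence,

$$
\limsup_n\mathbb P\bigl[D(t_0-Ls)<b(s)\text{ for all }s\bigr]\le4e^{ax-a^3/3}.
$$

Choose $C_1$ so that $b(s)\ge s+1$ for $s\ge C_1a$. By Lemma 5.2 and a union bound over unit intervals, $D(t_0-Ls)<b(s)$ for all such $s$, except with probability $Ce^{-ca}$. So with high probability $D(t_0-Ls)\ge b(s)$ for some $s\le C_1a$. On that range $b(s)\ge-C_2a^2$. ∎

Take $m_n=n\mathfrak a(t_n/n)$ and $\kappa=0$ in (1.5). Taylor's formula gives $Y_1(s)+s^2=D(t_n+Ls)+o(1)$ on compact sets. Lemmas 5.2 and 5.3 thus imply (P). By Theorem 1.3, the convergence (1.3) holds after subtracting a bounded deterministic sequence $c_n$ from the left-hand side.

**5.4.** *The centering.* It remains to show that $c_n\to0$. We need two facts about the Airy process. The first is the tail asymptotics

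$$
1-F(h)=\exp\bigl(-\tfrac43h^{3/2}+O(\log h)\bigr),\qquad h\to\infty. \tag{5.11}
$$

The second concerns the continuous distribution functions

$$
F(x;w)=\mathbb P\Bigl[\sup_{s\ge0}\bigl(\mathcal A_1(s)-s^2+B(s)-2ws\bigr)\le x\Bigr],
$$

where $B$ is as above and independent of $\mathcal A$. By [CLW] these are the rank one distributions of Baik, Ben Arous and Péché [BBP].

We use their Painlevé representation [BR], [Ba], in the normalization of [BV]. Let $q>0$ be the Hastings–McLeod solution of Painlevé II. Then $F(x;w)=F(x)f(x,w)$, where $f$ and a companion function $g$ satisfy

$$
f(x,0)=e^{-\int_x^\infty q},\qquad \partial_xg=qf-wg,\qquad f(x,-w)=e^{xw-w^3/3}g(x,w).
$$

In particular $g\ge0$ and $\partial_x(e^{xw}g)=e^{xw}qf$. The definition of $F(x;w)$ shows that $f$ increases with $w$. Integrating over $[x-1,x]$, we obtain for $a\ge1$

$$
F(x;-a)\ge F(x)e^{-a^3/3}\int_{x-1}^xe^{ay}q(y)f(y,0)\,dy\ge\frac{c(x)}a\,e^{ax-a^3/3}, \tag{5.12}
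$$

with $c(x)>0$.

*Proof of Theorem 1.1.* Pass to a subsequence along which $c_n\to\mathfrak c$, and put $t_0=t_n$. Then $D(t_0+Ls)\Rightarrow\mathcal A_1(s)+\mathfrak c$.

Fix $h>0$. Apply (5.5), Lemma 5.1(i) and (5.7) with $b=-a=\sqrt h$. Since (5.6) is increasing in the height, we get

$$
1-F(h-\mathfrak c)=\lim_n\mathbb P[D(t_0)\ge h]\le\exp\Bigl(-\int_{-\sqrt h}^{\sqrt h}(h-u^2)\,du\Bigr)=e^{-\frac43h^{3/2}}.
$$

If $\mathfrak c>0$, then by (5.11) the left-hand side exceeds the right-hand side by a factor $\exp(2\mathfrak c\sqrt h+O(\log h))$ as $h\to\infty$. Hence $\mathfrak c\le0$.

For the opposite inequality, fix $a\ge1$. By (5.10) with $A=c_0S/4$, and by Lemma 5.2, the probability that $\bar\Gamma(s)\le D(t_0-Ls)$ for some $s\ge S$ tends to zero as $S\to\infty$, uniformly in large $n$. On $[0,S]$ we use (5.9). Together with the time symmetry of $\mathcal A_1$, this gives

$$
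\liminf_n\mathbb P\bigl[\Gamma>X_1\text{ on }[r_{-a}+2,t_0]\bigr]\ge F(x-\mathfrak c;-a).
$$

Comparing with (5.8) and (5.12), we find that

$$
\frac{c(x-\mathfrak c)}a\,e^{-a\mathfrak c}\le2\qquad\text{for all }a\ge1 .
$$

Hence $\mathfrak c\ge0$. Every subsequential limit of $c_n$ is zero, and the theorem follows. ∎
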